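\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\bR{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\osc{\operatorname{osc}}

\title[Measurable coefficients and boundary data in $L_{q,p}$]{The Dirichlet problem with $L_{q,p}$ data for non-divergence parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet problem for non-divergence parabolic equations is shown to be solvable with boundary data in $L_{q,p}$ for large $p$ and $q$. The coefficients are independent of one variable transversal to the boundary, and merely measurable in time and in all the other variables. The boundary is a Lipschitz graph, which may move in time. The elliptic case is included. We deduce this from a theorem that holds for all measurable uniformly elliptic coefficients: the Poisson kernels of the vertical translates of the domain together form an $A_\infty$ weight. In particular, the parabolic measure of almost every translate is absolutely continuous.
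\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary value problem
\begin{equation}\label{eq}
\begin{aligned}
Lu:=u_t+a^{ij}(t,x)u_{x^ix^j}&=0&&\text{for } x^1>\varphi(t,x'),\\
u&=f(t,x')&&\text{for } x^1=\varphi(t,x'),
\end{aligned}
\end{equation}
where $x=(x^1,x')\in\bR^d$, $d\ge2$, and the data have finite mixed norm
$$
\|f\|_{L_{q,p}}=\Big(\int_{\bR}\Big(\int_{\bR^{d-1}}|f(t,x')|^p\,dx'\Big)^{q/p}dt\Big)^{1/q}.
$$
The matrix $(a^{ij})$ is measurable and uniformly elliptic. The function $\varphi$ is any Lipschitz function of $x'$ or, more generally, a regular parabolic Lipschitz function of $(t,x')$.

We prove two results. The first needs no further assumption on $a^{ij}$. The Poisson kernels $k(t,x',s)$ of the domains $\{x^1>\varphi+s\}$ exist for almost every $s$, and $k$ is an $A_\infty$ weight in $(t,x',s)$. The second assumes that $a^{ij}$ do not depend on $x^1$. Then the Poisson kernel of \eqref{eq} satisfies a reverse H\"older inequality, and \eqref{eq} is solvable, with an estimate of the nontangential maximal function, for all $f\in L_{q,p}$ with $p$ and $q$ large.

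Our starting point is the paper of Kim \cite{Kim}, which solves $Lu=f$ in $W^{1,2}_{q,p}$ when the coefficients other than $a^{11}$ are measurable in time and in one spatial variable. See \cite{Dong} for an extension. One would like to know in how many variables the coefficients can be merely measurable if an $L_p$-theory is to survive. For Sobolev estimates the answer is very few. They can fail for every $p\ne2$ already when $d=1$ \cite{Kr16,DL}, and for elliptic equations in three variables there is not even a $W^1_1$ estimate \cite{LST}. We show that the $L_p$-theory of boundary values behaves quite differently. It allows all variables but one, and for almost every position of the boundary it allows all of them.

For equations in divergence form the second result has a long history. It is due to Dahlberg \cite{Da} for the Laplacian and to Jerison and Kenig \cite{JK} for symmetric matrices. Nonsymmetric matrices were treated in \cite{KKPT} in the plane and by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} in all dimensions. The parabolic case is due to Auscher, Egert and Nystr\"om \cite{AEN}.

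To our knowledge the non-divergence counterpart has been open, even for elliptic equations in a half-space of dimension $d\ge3$. The known solvability results \cite{Ri,DW} impose Carleson conditions on the oscillation of the coefficients, or on their distance from an operator already known to be solvable. The closest work is that of Escauriaza, Hidalgo-Palencia and Hofmann \cite{EHH}. They prove the non-divergence version of the Kato square root estimate, which is the main tool in \cite{HKMP}, under the extra hypothesis that the positive adjoint solution is an $A_2$ weight. We use neither that hypothesis nor the Kato estimate. Note also that a Lipschitz boundary cannot be flattened within the class of non-divergence operators.

The idea of the proof is as follows. Let $W$ be a positive adjoint solution. The averages of $a^{ij}$ over dyadic cubes with respect to $W$ form a bounded martingale, so their increments are square summable. The Green function is $W$ times a H\"older continuous function, so it sees the coefficients only through these averages. Thus every operator $L$ acts like one with constant coefficients, up to errors that are square summable over the scales. This holds although $L$ may have no Sobolev estimates at all.

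Several ingredients are borrowed. Averaging against $W$ is the classical formula of homogenization theory. The properties of $W$ and of quotients of adjoint solutions go back to Bauman \cite{Bau}, Fabes and Stroock \cite{FS} and Escauriaza \cite{Es}. The boundary estimates and the doubling property go back to \cite{FSY,SY}. We prove the versions we need. Deducing $A_\infty$ from square summable flatness of a measure is the idea of Fefferman, Kenig and Pipher \cite{FKP}. Flatness was obtained by comparison with constant coefficients in \cite{DLM,BTZ}, for divergence form operators whose coefficients are assumed to satisfy a Carleson condition.

The assumptions and results are stated in section \ref{sec:main}. Section \ref{sec:adj} treats adjoint solutions, and section \ref{sec:avg} contains the square function estimate. The two theorems are proved in sections \ref{sec:p1} and \ref{sec:p2}.

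We end with the notation. The projection of a point $Z=(t,x^1,x')\in\bR^{d+1}$ is $z=(t,x')\in\bR^d$, and its time is $t(Z)$. Likewise $y$ is the projection of $Y$. Put $\|Z\|=\max\{|t|^{1/2},|x^1|,\dots,|x^d|\}$ and define $\|z\|$ in the same way. The open balls for these metrics are $Q_r(Z)$ and $\Delta_r(z)$. We write $(f)_E$ for the Lebesgue average of $f$ over $E$, and $v(E)=\int_Ev$. The constants $N$ depend only on the numbers $d,\delta,K$ of section \ref{sec:main} and on any parameters indicated. Finally, $A\asymp B$ means $A/N\le B\le NA$.

\section{Main results}\label{sec:main}

\begin{assumption}\label{as1}
The matrix $a=(a^{ij})$ is symmetric and measurable on $\bR^{d+1}$. For some $\delta\in(0,1)$ its eigenvalues lie in $[\delta,\delta^{-1}]$.
\end{assumption}

Let $\ell_{z,r}$ be the affine function of $x'$ closest to $\varphi$ in $L_2(\Delta_r(z))$, and set
$$
\beta(z,r)=r^{-1}\big(|\varphi-\ell_{z,r}|^2\big)_{\Delta_r(z)}^{1/2}.
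$$

\begin{assumption}\label{as2}
There is $K\ge1$ such that, for all $z,z'\in\bR^d$ and $R>0$,
$$
|\varphi(z)-\varphi(z')|\le K\|z-z'\|,\qquad
\int_0^R\!\int_{\Delta_R(z)}\beta(\zeta,r)^2\,d\zeta\,\frac{dr}{r}\le KR^{d+1}.
$$
\end{assumption}

Every Lipschitz function of $x'$ satisfies Assumption \ref{as2}, by \cite{Do}. In general these are the graphs of Lewis and Murray \cite{LM}. The second condition is necessary for the $A_\infty$ property even for the heat equation \cite{BHMN}.

Call $h(Z)=x^1-\varphi(z)$ the height of $Z$, and let $[z,s]$ be the point with projection $z$ and height $s$. Put $\Omega_s=\{h>s\}$ and $\Gamma_s=\{h=s\}$.

Suppose first that $a$ is smooth, by which we mean that its derivatives of all orders are bounded. Let $(t,X_t)$ be the diffusion with generator $L$ started at $Y\in\Omega_s$, and let $\tau_s$ be its exit time from $\Omega_s$. The \emph{parabolic measure} $\omega^Y_s$ is the law of the projection of the exit point. For bounded continuous $f$, the function $u(Y)=\int f\,d\omega_s^Y$ is the bounded solution of $Lu=0$ in $\Omega_s$ with boundary values $f$.

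If $a$ is only measurable, take smooth $a_n\to a$ a.e.\ satisfying Assumption \ref{as1}. For continuous $f$ with compact support, the corresponding solutions are equicontinuous in $(Y,s)$, by \cite{KS} and \eqref{decay} below. Along a subsequence the measures therefore converge weakly for all $Y$ and $s$. Any limit family is called a parabolic measure of $L$. This is the usual notion of good solution \cite{CEF}. The limit may depend on the sequence \cite{Na}, and our results hold for each limit.

A \emph{box} of radius $R$ is a set $\Delta_R(z_0)\times(s_0-R,s_0+R)$.

\begin{theorem}\label{th1}
Let Assumptions \ref{as1} and \ref{as2} hold. There is $\varepsilon=\varepsilon(d,\delta,K)>0$ with the following property. Let $B$ be the box above and $P=[z_0-(20R^2,0),\,s_0+4R]$. Then
$$
\omega_s^P(dz)\,ds=k(z,s)\,dz\,ds\quad\text{on } B,\qquad (k)_B\asymp R^{-d-1},
$$
and for every box $B'\subset B$
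\begin{equation}\label{RH}
\big(k^{1+\varepsilon}\big)_{B'}^{1/(1+\varepsilon)}\le N\exp\big((\log k)_{B'}\big).
\end{equation}
In particular, for almost every $s\in(s_0-R,s_0+R)$, the measure $\omega_s^P$ is equivalent to Lebesgue measure on $\Delta_R(z_0)$.
\end{theorem}

Exceptional values of $s$ are unavoidable, since elliptic measure can be singular even for continuous coefficients \cite{MMS}.

In the next theorem $\omega^Y=\omega_0^Y$ and
$$
u^*(z)=\sup\{|u([\zeta,\rho])|:\|\zeta-z\|<\rho\}.
$$

\begin{theorem}\label{th2}
Let Assumptions \ref{as1} and \ref{as2} hold, and let $a$ and its approximations $a_n$ be independent of $x^1$. Put $p_0=1+1/\varepsilon$.

\emph{(i)} Each $\omega^Y$ has a density $k^Y$. If $Y=[z-(10R^2,0),R]$, then
$$
\big((k^Y)^{1+\varepsilon}\big)_{\Delta_R(z)}^{1/(1+\varepsilon)}\le N(k^Y)_{\Delta_R(z)} .
$$

\emph{(ii)} Let $p,q\in(p_0,\infty)$ and $f\in L_{q,p}$. Then the solution $u(Y)=\int f\,d\omega^Y$ of \eqref{eq} is well defined, tends to $f$ nontangentially almost everywhere, and satisfies
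$$
\|u^*\|_{L_{q,p}}\le N(p,q)\|f\|_{L_{q,p}} .
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $a=a(x')$ satisfy Assumption \ref{as1}, with approximations of the same form, and let $\varphi(x')$ be Lipschitz. Then the elliptic measure of $a^{ij}(x')D_{ij}$ in $\{x^1>\varphi(x')\}$ is in $A_\infty$ with respect to surface measure. The $L_p$ Dirichlet problem is solvable for $p_0<p<\infty$.
\end{corollary}

The proof does not give the best value of $p_0$.

\section{Adjoint solutions for $a^{ij}$ depending on all variables}\label{sec:adj}

Until the last step of section \ref{sec:p1}, $a$ is smooth. We use four classical facts, with constants depending only on $d$, $\delta$ and the indicated parameter.

(H) If $u\ge0$ and $Lu=0$ in $Q_{2r}(Y)$, then $u(Y)\le Nu(Y')$ whenever $\|Y'-Y\|\le r$ and $t(Y')=t(Y)-r^2$ \cite{KS}.

(K) From any starting point, the expected time spent in a Borel set $E\subset Q_r(Z)$ is at most $Nr^2(|E|/|Q_r|)^{1/(d+1)}$ \cite[Chapter 2]{Kr80}.

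(T) Given a path from the starting point with duration at most $Tr^2$ and speed at most $T/r$, the process stays within $r/T$ of it with probability at least $1/N(T)$ \cite[Section I.8]{Bass}.

(G) The probability of moving a distance $\lambda r$ within time $r^2$ is at most $Ne^{-\lambda^2/N}$ \cite[Section I.8]{Bass}.

From a point of height at most $s+r$, a path going straight down crosses $\Gamma_s$. Applying (T) on a geometric sequence of scales, we find $\kappa\in(0,1)$ such that
\begin{equation}\label{decay}
\mathbb P_Y\big(\text{leave } Q_R(Y)\text{ before }\tau_s\big)\le N\big((h(Y)-s)/R\big)^\kappa .
\end{equation}
In particular, $\tau_s<\infty$ almost surely.

Next let $\theta\in(0,1)$ and suppose that
$$
h(Y),\,h(Y')\ge s+\theta r,\qquad \|Y-Y'\|\le r/\theta,\qquad t(Y')-t(Y)\ge\theta r^2 .
$$
Apply (T) to a path that goes up, across and down. With probability at least $1/N(\theta)$, the process from $Y$ remains in $\Omega_s$ until time $t(Y')$ and is then in $Q_{\theta r}(Y')$. Together with (H) this gives $u(Y')\le N(\theta)u(Y)$ for nonnegative solutions in $\Omega_s$. We refer to both statements as \emph{steering}.

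\begin{lemma}\label{carl}
Let $u(Y)=\int f\,d\omega^Y_s$, where $f\ge0$ is bounded, Borel, and zero on $\Delta_r(y_0)$. Suppose that
\begin{gather*}
s<h(Y_0)\le s+r/\theta,\qquad h(Y_1)\ge s+\theta r,\\
\|Y_1-Y_0\|\le r/\theta,\qquad t(Y_1)\le t(Y_0)-2r^2 .
\end{gather*}
Then $u(Y_0)\le N(\theta)\big((h(Y_0)-s)/r\big)^\kappa u(Y_1)$.
\end{lemma}

\begin{proof}
Let $Y\in Q_r(Y_0)\cap\Omega_s$ and $\rho=h(Y)-s$. Steer along the points $[y-(4^i\rho^2,0),s+2^i\rho]$ with $2^i\rho\le r/2$. This gives $u(Y)\le N(\theta)(r/\rho)^\gamma u(Y_1)$ for some $\gamma=\gamma(d,\delta,K)$.

Put $D(Y)=r-\|Y-Y_0\|$, and let $S$ be the supremum of $D^\gamma u$ over $Q_r(Y_0)\cap\Omega_s$. We may assume $S>0$. Choose $Y$ with $D(Y)^\gamma u(Y)\ge S/2$. Then $u\le2^{\gamma+1}u(Y)$ on $Q_{D(Y)/2}(Y)$, so \eqref{decay} forces $\rho\ge D(Y)/N$. Hence $S\le N(\theta)r^\gamma u(Y_1)$, and $u\le N(\theta)u(Y_1)$ on $Q_{r/2}(Y_0)$. Apply \eqref{decay} once more.
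\end{proof}

By translation and scaling we take $z_0=0$, $s_0=0$ and $R=1$ in Theorem \ref{th1}. Unless stated otherwise, the process starts at $P=[(-20,0),4]$, and $\omega_s=\omega_s^P$. Set
$$
\cR_\lambda=\{[z,s]:\|z\|<\lambda,\ |s|<\lambda\}.
$$
For $-\infty\le s<3$, let $G_s$ be the density of the occupation measure up to time $\tau_s$, where $\tau_{-\infty}=\infty$. It vanishes outside $\Omega_s$. The transition density $W=G_{-\infty}$ is positive in $\cR_3$. By It\^o's formula, for $\phi\in C_0^2(\cR_3)$ and finite $s$,
\begin{equation}\label{ito}
\int WL\phi\,dZ=0,\qquad \int G_sL\phi\,dZ=\int\phi([z,s])\,\omega_s(dz).
\end{equation}

Let $\Phi_s(Z,r)$ be the probability of visiting $Q_r(Z)$ no later than $\tau_s$. Let $\pi_s(Z,r)$ be the probability of passing, before $\tau_s$, through
$$
A(Z,r)=\{t=t(Z)-2r^2\}\cap Q_{r/(4K)}\big([z-(2r^2,0),\,h(Z)+r]\big).
$$
The points of this set have height at least $h(Z)+r/2$.

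\begin{lemma}\label{doub}
There is $\gamma=\gamma(d,\delta,K)$ such that, for $Z\in\cR_3$, $-\infty\le s\le h(Z)$, $r\le1$ and $\lambda\ge1$,
\begin{gather*}
\Phi_s(Z,1)\ge1/N,\qquad \Phi_s(Z,\lambda r)\le N\lambda^\gamma\Phi_s(Z,r),\\
\Phi_s(Z,r)\asymp\pi_s(Z,r)\asymp r^{-2}G_s(Q_r(Z)).
\end{gather*}
If $s=h(Z)$, then also $\Phi_s(Z,r)\asymp\omega_s(\Delta_r(z))$.
\end{lemma}

\begin{proof}
We drop $s$ and $Z$. By steering, there is $\gamma>0$ such that $\pi(r)\ge2^{-\gamma}\pi(2r)$ for $r\le1$, and $\pi(r)\ge1/N$ for $r\in[1/2,1]$. Thus $\pi(r)\ge r^\gamma/N$.

We claim that $\Phi(r)\le N\pi(r)$. Among the numbers $R=2^jr$, $j\ge0$, choose one that maximizes $R^{-\gamma}\Phi(R)$. If $R>1$, then $\Phi(r)\le r^\gamma$ and the claim holds. So let $R\le1$. We have $\Phi(\lambda R)\le(2\lambda)^\gamma\Phi(R)$ for all $\lambda\ge1$.

Take $\lambda\ge2$ and $\theta\in(0,1)$. Let $p$ be the probability that, at time $t(Z)-3R^2$, the process has not left $\Omega_s$, lies in $Q_{\lambda R}(Z)$, and has height at least $s+\theta R$. Classify the paths counted by $\Phi(R)$ according to their position at that time. Use \eqref{decay} for those of smaller height and (G) for those outside $Q_{\lambda R}(Z)$. The result is
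$$
\Phi(R)\le p+N\Phi(R)\Big(\lambda^\gamma\theta^\kappa+\sum_{i\ge0}(2^i\lambda)^\gamma e^{-4^i\lambda^2/N}\Big).
$$
Fix $\lambda$ large and then $\theta$ small, so that $\Phi(R)\le2p$. By steering, $p\le N\pi(R)$. The claim follows from
$$
\Phi(r)\le(r/R)^\gamma\Phi(R)\le N(r/R)^\gamma\pi(R)\le N\pi(r).
$$

Now fix $i=i(d,\delta,K)$ large. Then $A(Z,2^{-i}r)\subset Q_{r/2}(Z)$ and $\pi(r)\le N\pi(2^{-i}r)$. From this set, with probability at least $1/N$, the process spends time $r^2/N$ in $Q_r(Z)$ before $\tau_s$. If $s=h(Z)$, then by \eqref{decay} it exits above $\Delta_r(z)$ with probability at least $1/2$. Hence
$$
\pi(r)\le Nr^{-2}G_s(Q_r(Z))\le N\Phi(r),
$$
and $\pi(r)\le N\omega_s(\Delta_r(z))\le N\Phi(2Kr)$ if $s=h(Z)$. All the assertions follow from these bounds, the claim, and the first paragraph.
\end{proof}

Thus $W$ and $\omega_s$ are doubling, which we use freely. By (K) and the strong Markov property, for $Z\in\cR_3$, $r\le1$ and $E\subset Q_r(Z)$,
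\begin{equation}\label{ainf}
W(E)\le N(|E|/|Q_r|)^{1/(d+1)}\,W(Q_r(Z)).
\end{equation}

From now on a radius is \emph{small} if it is at most $r_0=r_0(d,\delta,K)$. We decrease $r_0$ finitely many times without comment. In this way earlier statements apply to bounded multiples of a small radius, and the small cubes that occur lie in $\cR_3$. We also decrease $\kappa$ once, in the next lemma. H\"older seminorms refer to the metric $\|\cdot\|$.

\begin{lemma}\label{hold}
Let $Z=[z,s]\in\cR_2$ and let $r$ be small. Then $g=G_s/W$ has a continuous version on $Q=Q_r(Z)$, which vanishes outside $\Omega_s$, and
$$
\sup_Qg+r^\kappa[g]_{\kappa;Q}\le Nr^2\,\omega_s(\Delta_r(z))/W(Q).
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $Y$ and $\rho$, and write $Q_\rho=Q_\rho(Y)$. Put $\Lambda=8K$ and
$$
Q^-=Q_{\Lambda\rho}\cap\{-9\rho^2<t-t(Y)<-8\rho^2\}.
$$
Suppose that $v,w\ge0$ are integrable and that $\int vL\phi\ge0\ge\int wL\phi$ for all nonnegative $\phi\in C_0^\infty(Q_{2\Lambda\rho})$. We show that
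\begin{equation}\label{ratio}
w(Q^-)\,v\le Nv(Q_{2\rho})\,w\quad\text{a.e.\ in }Q_\rho .
\end{equation}

Let $f\in C_0^\infty(Q_\rho)$ be nonnegative and not identically zero. Let $u$ solve $Lu=-f$ in $Q_{2\Lambda\rho}$ with zero lateral and terminal data. Let $M>0$ be the supremum of $u$ over $S=Q_{2\rho}\setminus Q_{3\rho/2}$. By (H) and (T), $u\ge M/N$ on $Q^-$.

Test $w$ with $\phi=\chi(t)\Theta(u)$. Here $\chi$ increases from $0$ to $1$ on the interval $-10\rho^2<t-t(Y)<-7\rho^2$, with $\chi'\ge\rho^{-2}/N$ on $Q^-$. The function $\Theta$ is smooth and convex, vanishes near $0$, and satisfies $0\le\Theta'\le1$. Then $L\phi\ge\chi'\Theta(u)-f$. Letting $\Theta(u)\to u$ gives
$$
M\rho^{-2}w(Q^-)\le N\int fw .
$$

To treat $v$, take a standard cutoff $\xi\in C_0^\infty(Q_{2\rho})$ equal to $1$ on $Q_{7\rho/4}$. Take also a smooth convex $\Theta$ with $\Theta(\sigma)=\sigma_+$ for $|\sigma|\ge M$. Define $\phi=u+M$ on $Q_{3\rho/2}$,
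$$
\phi=u+M-\Theta(u+M-3M\xi)\quad\text{on } S,
$$
and $\phi=0$ elsewhere. This function is smooth and nonnegative, and $L\phi\le-f+NM\rho^{-2}1_{Q_{2\rho}}$. Hence
$$
\int fv\le NM\rho^{-2}v(Q_{2\rho}).
$$
Since $f$ is arbitrary, the two bounds prove \eqref{ratio}.

\emph{Step 2.} By \eqref{ito} we may take $v=G_s$ and $w=W$. With Lemma \ref{doub}, this gives the required bound for the essential supremum of $g$ over $Q_{2r}(Z)$.

Let $m_-$ and $m_+$ be the essential infimum and supremum of $g$ over $Q_{2\Lambda\rho}(Y)$. Suppose this cube misses $\Gamma_s$. Then both $m_+W-G_s$ and $G_s-m_-W$ are admissible as $w$, and one of them has $w(Q^-)\ge\frac12(m_+-m_-)W(Q^-)$. By \eqref{ratio} with $v=W$,
$$
\osc_{Q_\rho(Y)}g\le(1-1/N)(m_+-m_-).
$$

The same inequality holds if $Y\in\Gamma_s$. In that case $m_-=0$, the function $w=m_+W-G_s$ is still admissible, and $Q^-$ contains a cube of radius $\rho/2$ below $\Gamma_s$, on which $w=m_+W$.

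Combining the two cases, for every $Y$ we obtain
$$
\osc_{Q_\rho(Y)}g\le(1-1/N)\osc_{Q_{7\Lambda^2\rho}(Y)}g .
$$
Iteration finishes the proof.
\end{proof}

The last lemma of this section compares neighboring levels.

\begin{lemma}\label{level}
If $[z,s],[z,s']\in\cR_2$, $r$ is small, and $0<s-s'\le r$, then $\omega_{s'}(\Delta_r(z))\asymp\omega_s(\Delta_r(z))$.
\end{lemma}

\begin{proof}
Put $Z=[z,s]$. One inequality follows from Lemma \ref{doub}, because $\Phi_s(Z,r)\le\Phi_{s'}([z,s'],2r)$. For the other, let $u(Y)=\omega^Y_{s'}(\Delta_r(z))$. The strong Markov property gives
$$
u(P)=\int u([\zeta,s])\,\omega_s(d\zeta).
$$

Let $R\in[4r,1/2]$ be a power of $2$. If $R/2\le\|\zeta-z\|<R$, then by Lemma \ref{carl}
$$
u([\zeta,s])\le N(r/R)^\kappa\inf_{A(Z,2R)}u .
$$
Moreover, $\omega_s(\Delta_R(z))\le N\pi_s(Z,2R)$ and $\pi_s(Z,2R)\inf_{A(Z,2R)}u\le u(P)$. So this annulus contributes at most $N(r/R)^\kappa u(P)$.

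Now let $\|\zeta-z\|\ge1/2$. A path from $[\zeta,s]$ that exits $\Omega_{s'}$ above $\Delta_r(z)$ must first leave $Q_{1/4}([\zeta,s])$ and then meet $\partial Q_{1/4}(Z)$. At each point of $\Omega_{s'}\cap\partial Q_{1/4}(Z)$, either the projection is at distance at least $1/(4K)$ from $z$, or the height is at least $s+1/4$. There $u\le Nu(P)$, by Lemma \ref{carl} or by steering, respectively. Hence $u([\zeta,s])\le Nr^\kappa u(P)$ by \eqref{decay}.

Summing, for $\lambda\ge8$ we get
$$
u(P)\le\omega_s(\Delta_{\lambda r}(z))+N(\lambda^{-\kappa}+r^\kappa)u(P).
$$
Choose $\lambda$ large, absorb the last term, and use doubling.
\end{proof}

\section{Averages of $a^{ij}$ and of the boundary}\label{sec:avg}

Let $Z=[z,s]\in\cR_2$ and let $r$ be small. Define
$$
\alpha(Z,r)=\min_{\bar a}\,\sup_f\,\frac{1}{W(Q_r(Z))}\Big|\int(a-\bar a)fW\,dY\Big| .
$$
Here $\bar a$ ranges over the constant matrices satisfying Assumption \ref{as1}, and $f$ ranges over the functions that vanish outside $Q_r(Z)$ and have $r^\kappa[f]_{\kappa;\bR^{d+1}}\le1$. Let $\bar a_{Z,r}$ be a minimizer. Define also $b(Z,r)\ge0$ by
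$$
b(Z,r)^2=\sum_{k\ge0}\frac{2^{-k}}{\omega_s(\Delta_r(z))}\int_{\Delta_r(z)}\beta(\zeta,2^{1-k}r)^2\,\omega_s(d\zeta).
$$

The slope of $\ell_{z,r}$ is at most $N$, and $|\ell_{z,r}-\varphi|\le Nr$ on $\Delta_r(z)$. By equivalence of norms on affine functions,
\begin{equation}\label{aff}
\sup_{\Delta_R(z)}|\ell_{z,r}-\ell_{z,r/2}|\le NR\,\beta(z,r)\qquad(R\ge r).
\end{equation}
For $\zeta\in\Delta_r(z)$ we have in the same way $|\ell_{z,r}-\ell_{\zeta,2r}|(\zeta)\le Nr\beta(\zeta,2r)$. Telescoping gives
$$
|\varphi-\ell_{z,r}|(\zeta)\le Nr\sum_{k\ge0}2^{-k}\beta(\zeta,2^{1-k}r).
$$
Also $\beta(z,r)\le N\beta(\zeta,2r)$. Therefore
\begin{equation}\label{bb}
\beta(z,r)+\frac{1}{r\,\omega_s(\Delta_r(z))}\int_{\Delta_r(z)}|\varphi-\ell_{z,r}|\,d\omega_s\le Nb(Z,r).
\end{equation}
We put
$$
r_j=2^{-j},\qquad e_j(Z)=\alpha(Z,r_j)+b(Z,r_j).
$$

A dyadic cube $I\subset\bR^{d+1}$ of side $r_I$ has length $r_I^2$ in time and $r_I$ in each spatial variable. The following consequence of \eqref{ainf} is standard.

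\begin{lemma}\label{trans}
Let $\mu$ and $\nu$ be the measures $dZ$ and $W\,dZ$, in either order. Let $I_0\subset\cR_3$ be a dyadic cube of small side. Suppose that numbers $c_J\ge0$ satisfy $\sum_{J\subset I}c_J\mu(J)\le C\mu(I)$ for all dyadic $I\subset I_0$. Then $\sum_{J\subset I_0}c_J\nu(J)\le NC\nu(I_0)$.
\end{lemma}

\begin{proof}
Apply \eqref{ainf} to $E$ or to $I\setminus E$. We obtain $\theta=1/N$ such that, for $E\subset I$, the inequality $\mu(E)\le\theta\mu(I)$ implies $\nu(E)\le(1-\theta)\nu(I)$.

Select the maximal $J\subset I_0$ with $\sum_{J\subset J'\subset I_0}c_{J'}>C/\theta$. By Chebyshev's inequality their union has $\mu$-measure at most $\theta\mu(I_0)$. So it has $\nu$-measure at most $(1-\theta)\nu(I_0)$. The cubes not contained in a selected one contribute at most $C\theta^{-1}\nu(I_0)$ to the sum. Repeat the argument in each selected cube and sum the geometric series.
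\end{proof}

The next estimate holds with no regularity assumption on $a$. It replaces the Carleson conditions imposed in earlier work.

\begin{lemma}\label{square}
If $I_0\subset\cR_2$ is a dyadic cube of small side $r_{j_0}$, then
$$
\sum_{j\ge j_0}\int_{I_0}e_j^2\,dZ\le N|I_0| .
$$
\end{lemma}

\begin{proof}
Put $c_I=(\alpha(\cdot,r_I)^2)_I$ and $c'_I=(b(\cdot,r_I)^2)_I$. By Lemma \ref{trans} it is enough to prove, for every such $I_0$, that
\begin{equation}\label{pack}
\sum_{I\subset I_0}(c_I+c_I')W(I)\le NW(I_0).
\end{equation}

\emph{The coefficients.} Consider the $2^{d+1}$ nested grids whose division points at step $j$ are $4^{-j}(\mathbb Z+\iota/3)$ in time and $2^{-j}(\mathbb Z+(-1)^j\iota/3)$ in space. Here $\iota\in\{0,1\}$ is chosen separately for each coordinate. For each $I$, one of these grids has a cube $\hat I$ of side $16r_I$ that contains $Q_{r_I}(Z)$ for all $Z\in I$.

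For a cube $J$ of any of these grids, let $a_J=W(J)^{-1}\int_JaW$. Let $d_J$ be equal to $a_{J'}-a_J$ on each child $J'$ of $J$, and to zero outside $J$. Within one grid the $d_J$ are orthogonal in $L_2(W)$, and $\int d_JW=0$. On $\hat I$ we have $a-a_{\hat I}=\sum_{J\subset\hat I}d_J$.

If $r_I^\kappa[f]_\kappa\le1$, then $|\int d_JfW|\le(r_J/r_I)^\kappa\int|d_J|W$. Take $\bar a=a_{\hat I}$ and use the Cauchy--Schwarz inequality. This gives
$$
c_IW(I)\le N\sum_{J\subset\hat I}(r_J/r_I)^\kappa\int|d_J|^2W .
$$
For given $J$ and $r_I$ there are at most $N$ cubes $I$ with $J\subset\hat I$. All the $J$ that occur lie in at most $N$ grid cubes of side $16r_{I_0}$ meeting $I_0$. Since $a$ is bounded, orthogonality gives $\sum_{I\subset I_0}c_IW(I)\le NW(I_0)$.

\emph{The boundary.} We return to the standard grid. Let $\beta_J$ be the supremum of $\beta(\cdot,2r_J)$ over the projection of $J$. Then $\beta_J\le N\beta(\zeta,\rho)$ for $\zeta$ in that projection and $\rho\in[3r_J,6r_J]$. So Assumption \ref{as2} gives $\sum_{J\subset I}\beta_J^2|J|\le N|I|$. By Lemma \ref{trans},
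\begin{equation}\label{bW}
\sum_{J\subset I}\beta_J^2W(J)\le NW(I).
\end{equation}

Let $Z=[z,s]\in I$ and $r=r_I$. Suppose that $J$ has side $\rho=2^{-k}r$ and contains a point $Y\in\Gamma_s$ with $y\in\Delta_r(z)$. Since $g(Y)=0$, Lemmas \ref{doub} and \ref{hold} give
$$
\omega_s\{\zeta:[\zeta,s]\in J\}\le N\rho^{-2}G_s(Q_\rho(Y))\le N2^{(2-\kappa)k}\,\frac{W(J)}{W(I)}\,\omega_s(\Delta_r(z)).
$$
Let $\mathcal J_k(I)$ be the family of dyadic cubes of side $2^{-k}r_I$ within distance $Kr_I$ of $I$. We conclude that
$$
b(Z,r_I)^2\,W(I)\le N\sum_{k\ge0}2^{(1-\kappa)k}\sum_{J\in\mathcal J_k(I),\ J\cap\Gamma_{h(Z)}\ne\emptyset}\beta_J^2W(J).
$$
The oscillation of $h$ on $J$ is at most $Nr_J$. So the points $Z$ for which $\Gamma_{h(Z)}$ meets $J$ fill at most the fraction $N2^{-k}$ of $I$. Averaging over $Z\in I$, we get
$$
c_I'W(I)\le N\sum_{k\ge0}2^{-\kappa k}\sum_{J\in\mathcal J_k(I)}\beta_J^2W(J).
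$$
For given $J$ and $k$ there are at most $N$ cubes $I$ with $J\in\mathcal J_k(I)$. Sum over $I\subset I_0$, and apply \eqref{bW} to the cubes of $\mathcal J_0(I_0)$. This proves \eqref{pack}.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec:p1}

In the next three lemmas $Z=[z,s]\in\cR_2$ is fixed. We write $G=G_s$, $\omega=\omega_s$, $e_j=e_j(Z)$, $Q_r=Q_r(Z)$ and $\Delta_r=\Delta_r(z)$. Let $L_j$ be the operator with the constant matrix $\bar a_j=\bar a_{Z,r_j}$, and put
$$
\ell_j=\ell_{z,r_j},\qquad H_j=\{x^1>\ell_j+s\}.
$$
The trace of $\phi$ on $\partial H_j$, regarded as a function on $\bR^d$, is denoted by $T_j\phi$.

\begin{lemma}\label{test}
Let $i\le j$ and let $r=r_i$ be small. Suppose that $\phi\in C_0^4(Q_{r/2})$ and $r^{2m+n}|\partial_t^mD_x^n\phi|\le1$ for $2m+n\le4$. Then
$$
\Big|\int_{H_j}GL_j\phi\,dY-\int T_j\phi\,d\omega\Big|\le N(e_i+\dots+e_j)\,\omega(\Delta_r).
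$$
\end{lemma}

\begin{proof}
Put $E=e_i+\dots+e_j$. Using the same bump function on $Q_{r_{k+1}}$ in the definitions of $\alpha(Z,r_k)$ and $\alpha(Z,r_{k+1})$, we see that $|\bar a_k-\bar a_{k+1}|\le N(e_k+e_{k+1})$. Together with \eqref{aff} and \eqref{bb}, this yields
\begin{equation}\label{drift}
|\bar a_i-\bar a_j|\le NE,\qquad \int_{\Delta_r}|\varphi-\ell_j|\,d\omega\le NrE\,\omega(\Delta_r).
\end{equation}
We make three changes in the second identity of \eqref{ito}. Each produces an error of at most $NE\omega(\Delta_r)$.

First we replace $L$ by $L_j$. Write $GD^2\phi=(gD^2\phi)W$. By Lemma \ref{hold}, each entry of $gD^2\phi$ is $N\omega(\Delta_r)/W(Q_r)$ times a function admissible in the definition of $\alpha(Z,r)$. This controls the passage from $a$ to $\bar a_i$. The passage from $\bar a_i$ to $\bar a_j$ is controlled by \eqref{drift} and the bound $G(Q_r)\le Nr^2\omega(\Delta_r)$.

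Second we replace $\phi([\cdot,s])$ by $T_j\phi$. This is covered by \eqref{drift}.

Third we discard the set $S=Q_{r/2}\cap\Omega_s\setminus H_j$, at the cost $Nr^{-2}G(S)$. Put $\rho=\theta|\varphi-\ell_j|$, with $\theta=1/N$ so small that $\rho$ has Lipschitz constant $1/2$ and $\rho\le r/2$ on $\Delta_r$. A point of $S$ with projection $\zeta$ satisfies $0<h-s\le\rho(\zeta)/\theta$. By Vitali's lemma there are disjoint sets $\Delta_{\rho_n}(\zeta_n)\subset\Delta_r$, where $\rho_n=\rho(\zeta_n)$, whose fivefold dilates cover the projection of $S$. Then $S\subset\bigcup_nQ_{N\rho_n}([\zeta_n,s])$. Since $\rho\ge\rho_n/2$ on $\Delta_{\rho_n}(\zeta_n)$, Lemma \ref{doub} gives
$$
G(S)\le N\sum_n\rho_n^2\,\omega(\Delta_{\rho_n}(\zeta_n))\le Nr\int_{\Delta_r}|\varphi-\ell_j|\,d\omega .
$$
It remains to use \eqref{drift} again.
\end{proof}

For a function $\psi$ on $\bR^d$ put $\psi_r(t,x')=r^{-d-1}\psi(t/r^2,x'/r)$. Fix a nonnegative $\eta\in C_0^\infty(\Delta_1(0))$, even in each variable, with $\int\eta=1$ and $\eta(0)>0$. Then
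$$
U(Z,r):=(\eta_r*\omega_s)(z)\asymp r^{-d-1}\omega_s(\Delta_r(z)).
$$
We write $U_j=U(Z,r_j)$.

\begin{lemma}\label{slow}
There is an integer $n=n(d,\delta,K)\ge1$ such that $U_j\le\sqrt2\,U_{j+1}$ whenever $r_{j-n}$ is small and $e_{j-n}+\dots+e_j\le1/n$.
\end{lemma}

\begin{proof}
Suppose there is a counterexample for every $n$, each with its own $a$, $\varphi$, $Z$ and $j$. Translate $Z$ to the origin and dilate $r_j$ to $1$. Normalize the measures $\omega$ and $r_j^{-2}1_{H_j}G\,dY$ by dividing by $\omega(\Delta_{r_j})$.

By Lemma \ref{doub}, along a subsequence they converge weakly to measures $\omega_\infty\ne0$ and $G_\infty$ of polynomial growth. We may assume that $\bar a_j$ and $H_j$ converge as well. After an affine change of the spatial variables, the limits of $L_j$ and $H_j$ are $L_\infty=\partial_t+\Delta$ and $\{x^1>0\}$. The measure $G_\infty$ is supported in $\{x^1\ge0\}$. By Lemma \ref{test},
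\begin{equation}\label{lim}
\int L_\infty\phi\,dG_\infty=\int\phi|_{x^1=0}\,d\omega_\infty\qquad\text{for all }\phi\in C_0^\infty(\bR^{d+1}).
\end{equation}

Take $\phi$ odd in $x^1$. It follows that $G_\infty$ minus its mirror image is a tempered solution of the heat equation in $\bR^{d+1}$. Its Fourier transform is supported at the origin, so it is a polynomial. This polynomial has the form $x^1p(t,x',(x^1)^2)$ and is nonnegative for $x^1>0$.

Then $p(t,x',|w|^2)$, with $w\in\bR^3$, is a nonnegative caloric polynomial. Such a polynomial is constant. Otherwise its top parabolically homogeneous part would be nonnegative, caloric, and zero at the origin, hence identically zero by the strong maximum principle. Thus $G_\infty=cx^1\,dY$ on $\{x^1>0\}$.

Let $\psi\in C_0^\infty(\bR^d)$, and let $\chi(x^1)$ be a cutoff equal to $1$ near zero. In \eqref{lim} take
$$
\phi=\chi(x^1)\big(\psi-\tfrac12(x^1)^2(\psi_t+\Delta_{x'}\psi)\big).
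$$
Then $L_\infty\phi=0$ on $\{x^1=0\}$, and integration by parts gives $\int\psi\,d\omega_\infty=c\int\psi$. So $\omega_\infty$ is a positive multiple of Lebesgue measure. Hence $U_j/U_{j+1}\to1$, a contradiction.
\end{proof}

Let $z^l$ run through the coordinates $t,x^2,\dots,x^d$ of $\bR^d$, and write $\partial_l=\partial/\partial z^l$. The $2d$ functions $z^l\eta$ and $\partial_l\eta$ have mean zero. Let $\sigma_j=\sigma_j(Z)$ be the supremum of
$$
|(\psi_r*\omega_s)(z)|/U(Z,r)
$$
over these functions $\psi$ and over $r\in(r_{j+1},r_j]$. By doubling, $\sigma_j\le N$.

\begin{lemma}\label{flat}
If $r_{j_0}$ is small, then $\sum_{j\ge j_0}\sigma_j^2\le N+N\sum_{j\ge j_0}e_j^2$.
\end{lemma}

\begin{proof}
We first show that, for $j_0\le m\le j$,
\begin{equation}\label{two}
\sigma_jU_j\le N2^{m-j}U_m+N\sum_{i=m}^j2^{i-j}U_i\,(e_i+\dots+e_j).
\end{equation}
Take $\psi$ and $r$ as in the definition of $\sigma_j$. Let $v$ be the bounded solution of $L_jv=0$ in $H_j$ with $T_jv=\psi_r(z-\cdot)$. An affine change of variables with bounded distortion reduces this to the heat equation in a half-space. The Poisson kernel of that problem is smooth away from the origin and parabolically homogeneous of degree $-d-1$. Since $\psi$ is smooth and has mean zero,
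$$
|\partial_t^kD_x^{k'}v(Y)|\le N(k,k')\,r_j\big(r_j+\|Y-Z\|\big)^{-d-2-2k-k'} .
$$
Extend $v$ across $\partial H_j$ by a reflection of high order, so that it is $C^4$ and these bounds persist for $2k+k'\le4$.

Let $\chi_i\in C_0^\infty(Q_{r_i/2})$ be standard cutoffs equal to $1$ on $Q_{r_i/4}$. There is $j'\le j$, with $j-j'\le N$, such that $T_j(\chi_iv)=T_jv$ for all $i\le j'$. If $m>j'$, then \eqref{two} follows from $\sigma_j\le N$ and doubling. Otherwise write
$$
\chi_mv=\chi_{j'}v+\sum_{m\le i<j'}(\chi_i-\chi_{i+1})v .
$$
The term with index $i$, divided by $Nr_jr_i^{-d-2}$, is admissible in Lemma \ref{test} at scale $r_i$. The resulting errors add up to at most the sum in \eqref{two}. Since $L_jv=0$ in $H_j$, we also have
$$
\Big|\int_{H_j}GL_j(\chi_mv)\,dY\Big|\le Nr_jr_m^{-d-4}G(Q_{r_m})\le N2^{m-j}U_m .
$$
This proves \eqref{two}.

Take $n$ from Lemma \ref{slow}. Call an index $i\ge j_0$ \emph{bad} if $i<j_0+n$ or if $e_{i-n}+\dots+e_i>1/n$. The number of bad indices is at most $n+N\sum_{i\ge j_0}e_i^2$. Let $m(j)$ be the largest bad index not exceeding $j$. By Lemma \ref{slow} and one use of doubling, $U_i\le N2^{(j-i)/2}U_j$ for $m(j)\le i\le j$. So \eqref{two} with $m=m(j)$ gives
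$$
\sigma_j\le N2^{(m(j)-j)/2}+N\sum_{i=j_0}^j2^{(i-j)/2}e_i .
$$
The sum $\sum_j2^{m(j)-j}$ is at most twice the number of bad indices. Young's inequality takes care of the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Put $\mu(dz\,ds)=\omega_s(dz)\,ds$. Let $B'\subset B$ be a box with center $(z_1,s_1)$ and small radius $R$, and put $m=R^{-d-1}\omega_{s_1}(\Delta_R(z_1))$. By Lemmas \ref{doub} and \ref{level},
\begin{equation}\label{top}
U([z,s],R)\asymp m\quad\text{for } z\in\Delta_{2R}(z_1),\ |s-s_1|\le R .
\end{equation}
For the same $s$ we have $\omega_s(\Delta_{3R}(z_1))\le NmR^{d+1}$, and $\mu(B')\asymp\mu(\overline{B'})\asymp m|B'|$.

\emph{Step 1: the logarithm.} Fix $s$ and regard $U$ as a function of $z$ and $r$. Let $n_l=2$ for the time variable and $n_l=1$ for the others. Direct differentiation gives
$$
r\partial_rU=-\sum_ln_lr^{n_l}\partial_l\big((z^l\eta)_r*\omega_s\big),\qquad
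r^{n_l}\partial_lU=(\partial_l\eta)_r*\omega_s .
$$
Let $\xi\in C_0^\infty(\Delta_{2R}(z_1))$ be a standard cutoff equal to $1$ on $\Delta_R(z_1)$. Integrating by parts, for $r\le R$ and $r\in(r_{j+1},r_j]$ we find
$$
\Big|r\frac{d}{dr}\int\xi\log U\,dz\Big|\le NrR^{d}+N\int\xi(z)\,\sigma_j([z,s])^2\,dz .
$$
Integrate this against $dr/r$ and over $|s-s_1|<R$. The map $(z,s)\mapsto[z,s]$ preserves Lebesgue measure. The points involved are covered by at most $N$ dyadic cubes in $\cR_2$ of side $r_{j_0}\in[R,2R)$. So Lemmas \ref{flat} and \ref{square} bound the integral of the right-hand side by $N|B'|$. With \eqref{top} we obtain, for all $r\le R$,
$$
\int_{s_1-R}^{s_1+R}\!\int\xi\log\big(U([z,s],r)/m\big)\,dz\,ds\ge-N|B'| .
$$
The positive part of the logarithm is at most $U/m$, and so contributes at most $N|B'|$. Hence $(\log^-(U/m))_{B'}\le N$.

Let $k(z,s)=\liminf_{j\to\infty}U([z,s],r_j)$. For each $s$ this is the density of the absolutely continuous part of $\omega_s$, and the limit exists almost everywhere. By Fatou's lemma,
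\begin{equation}\label{log}
\big(\log^-(k/m)\big)_{B'}\le N .
\end{equation}

\emph{Step 2: higher integrability.} By \eqref{log}, $k\ge m/N$ on three quarters of $B'$. So any $F\subset B'$ with $|F|\ge|B'|/2$ satisfies
\begin{equation}\label{ample}
\mu(F)\ge\mu(\overline{B'})/N .
\end{equation}
This holds in every small box contained in $B$.

Subdivide $B'$ dyadically, each box having $2^{d+2}$ disjoint children. Put $\lambda_i=2^{i(d+3)}\mu(B')/|B'|$. For $i\ge0$ let $E_i$ be the union of the maximal dyadic boxes $D$ with $\mu(D)>\lambda_i|D|$. Each such $D$ has $\mu(D)\le2^{d+2}\lambda_i|D|$, so $|E_{i+1}\cap D|\le|D|/2$. Applying \eqref{ample} in each $D$, we get
$$
\mu(E_i)\le(1-1/N)^i\mu(B').
$$
On $B'\setminus E_i$ the measure $\mu$ is at most $\lambda_i$ times Lebesgue measure. Thus $\mu$ is absolutely continuous on $B'$, and its density is $k$. For small $\varepsilon=\varepsilon(d,\delta,K)$,
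$$
\int_{B'}k^{1+\varepsilon}\,dz\,ds\le\lambda_0^\varepsilon\mu(B')+\sum_{i\ge0}\lambda_{i+1}^\varepsilon\mu(E_i)\le Nm^{1+\varepsilon}|B'| .
$$
Together with \eqref{log}, this proves \eqref{RH} for small boxes. Since these cover $B$, the measure $\mu$ has the density $k$ on $B$.

Any other box in $B$ splits, up to a null set, into at most $N$ small boxes of radius at least $1/N$. On these $m\asymp1$ by Lemma \ref{doub}. This gives \eqref{RH} in general, and also $(k)_B\asymp1$.

\emph{Step 3: measurable coefficients.} The densities $k_n$ that correspond to $a_n$ are bounded in $L_{1+\varepsilon}(B)$. Hence the limit measure has a density $k$, and $k_n\to k$ weakly in $L_{1+\varepsilon}(B)$. The left-hand side of \eqref{RH} is weakly lower semicontinuous. On nonnegative functions, $(\log k)_{B'}$ is concave and, by Fatou's lemma, upper semicontinuous in norm. So it is weakly upper semicontinuous, and \eqref{RH} passes to the limit.
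\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec:p2}

We begin with smooth $a$ independent of $x^1$. Fix $z\in\bR^d$ and put $Y_R=[z-(10R^2,0),R]$. Let $P$ be the point in Theorem \ref{th1} for $z_0=z$ and $s_0=0$. Let $P_s$ be $P$ moved down by $s$ in the $x^1$ direction. Translation invariance gives $\omega_s^P=\omega^{P_s}$. By steering, $\omega^{Y_R}\le N\omega^{P_s}$ for $|s|<R$. Average over $s$, and apply H\"older's inequality and Theorem \ref{th1}. For Borel $f\ge0$ we get
\begin{equation}\label{loc}
\int_{\Delta_R(z)}f\,d\omega^{Y_R}\le\frac NR\int_Bf(\zeta)k(\zeta,s)\,d\zeta\,ds\le N(f^{p_0})_{\Delta_R(z)}^{1/p_0}.
\end{equation}

Now let $Y=[z,\rho]$ and let $f\ge0$ be bounded. By steering, the integral of $f$ over $\Delta_\rho(z)$ against $\omega^Y$ is at most $N$ times the same integral against $\omega^{Y_\rho}$. For $R=2^j\rho$ with $j\ge1$, Lemma \ref{carl} gives
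$$
\int_{\Delta_R(z)\setminus\Delta_{R/2}(z)}f\,d\omega^Y\le N2^{-j\kappa}\int_{\Delta_R(z)}f\,d\omega^{Y_R}.
$$
Summing and using \eqref{loc}, we arrive at
\begin{equation}\label{point}
\int|f|\,d\omega^{[z,\rho]}\le N\sum_{j\ge0}2^{-j\kappa}\big(|f|^{p_0}\big)_{\Delta_{2^j\rho}(z)}^{1/p_0}.
\end{equation}

For continuous $f$ with compact support, \eqref{point} passes to the limit $a_n\to a$. By duality, each limit measure $\omega^Y$ has a density that is locally in $L_{1+\varepsilon}$. Then \eqref{loc} and \eqref{point} hold for measurable $a$ and all Borel $f$.

By steering and \eqref{decay}, $\omega^{Y_R}(\overline{\Delta_{R/2}(z)})\ge1/N$, and this also survives the limit. Hence $(k^{Y_R})_{\Delta_R(z)}\ge R^{-d-1}/N$. The dual form of \eqref{loc} is now assertion (i).

Let $M$ be the maximal operator over the sets $\Delta_r$. By \eqref{point},
\begin{equation}\label{max}
u^*\le N\big(M|f|^{p_0}\big)^{1/p_0}.
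\end{equation}
The operator $M$ is dominated by the composition of the Hardy--Littlewood operators in $t$ and in $x'$. By the Fefferman--Stein vector-valued inequality, it is bounded on $L_{q/p_0,\,p/p_0}$. This proves the estimate in (ii).

For continuous $f$ with compact support, \eqref{decay} shows that $u$ attains its boundary values continuously, with a modulus independent of $n$. Such functions are dense in $L_{q,p}$. The maximal estimate then gives nontangential convergence almost everywhere for all $f\in L_{q,p}$. This completes the proof of Theorem \ref{th2}.

To prove Corollary \ref{cor}, observe that in the time-independent case the elliptic measure is the image of $\omega^Y$ under $(t,x')\mapsto x'$. Apply \eqref{point} to functions $f(x')$ supported in a cube of radius $\rho$, with the pole at height $\rho$ above its center. The elliptic measure of that cube is at least $1/N$. We therefore obtain the scale-invariant reverse H\"older inequality for the Poisson kernel with exponent $1+\varepsilon$, which is the $A_\infty$ property. The $L_p$ estimate is \eqref{max} for $f=f(x')$, and the boundary values are attained as before. \qed

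\end{document}
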